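\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{CP}{Convergence Problem}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\bF}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CV}{\mathcal V}
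\newcommand{\CZ}{\mathcal Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\Aff}{\operatorname{Aff}(\Q)}

\begin{document}

\title[Extremal densities for polynomial patterns]{Convergence of Extremal Densities for Polynomial Patterns in Prime Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Croot proved that the least proportion of three-term progressions in a subset of $\F_p$ of given density converges as $p\to\infty$. Candela and Sisask extended this to linear systems of finite complexity, and proved the same for the largest density of a set avoiding such systems. We show that both limits exist for all polynomial progressions, with arbitrary constant terms and any number of parameters, and for all linear systems, with no restriction on the complexity. In particular, the limits do not depend on how the polynomials factor modulo $p$. The main new step is to describe a nilsequence by its logarithmic derivative. In these coordinates the constraints satisfied along a polynomial pattern are affine, and periodicity follows from a condition on denominators. We also prove a removal lemma for polynomial patterns, and deduce that a common complex zero suffices for the polynomial Szemer\'edi theorem in all large prime fields.
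\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

By Szemer\'edi's theorem, a subset of $\F_p$ of density $\alpha>0$ contains a positive proportion of all $k$-term arithmetic progressions. The least possible proportion is not known. It is not even obvious that it settles down as $p$ grows, because there is no homomorphism between two prime fields along which an extremal set could be moved. Answering a question of Green, Croot~\cite{Croot} proved that it converges when $k=3$. Candela and Sisask~\cite{CS14} extended this to all systems of linear forms of finite complexity, that is, systems in which no two forms are proportional. For these systems they also proved that the largest density of a solution-free set converges. This generalizes their earlier answer~\cite{CS11} to the analogue for $\F_p$ of a question of Ruzsa.

In view of the polynomial Szemer\'edi theorem of Bergelson and Leibman~\cite{BL}, one would like to know whether the same is true for polynomial progressions. Here the arithmetic of $p$ could matter. For example, the progression
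\begin{equation}\label{E:gauss}
x,\quad x+f(y),\quad x+2f(y),\quad x+f(y)^2,\qquad f(y)=y^2+1,
\end{equation}
collapses to a single point for some $y$ if $p\equiv1\pmod 4$, and never does if $p\equiv3\pmod 4$.

We treat the linear and the polynomial questions together. A \emph{pattern} is a tuple $\Phi=(\phi_1,\ldots,\phi_k)$ of polynomials of the form
\[
\phi_i(x,y)=a_ix+P_i(y),\qquad a_i\in\Z\setminus\{0\},\quad P_i\in\Z[y_1,\ldots,y_m].
\]
Polynomial progressions are the patterns with $a_1=\cdots=a_k=1$. Every system of non-constant affine-linear forms over $\Z$ becomes a pattern after a unimodular change of variables: take as first basis vector a primitive vector on which none of the linear parts vanishes. For $A_1,\ldots,A_k\subseteq\F_p$ let
\[
t_\Phi(A_1,\ldots,A_k):=\E_{x\in\F_p,\,y\in\F_p^m}\prod_{i=1}^k\one_{A_i}(\phi_i(x,y)),
\]
and let $t_\Phi(A):=t_\Phi(A,\ldots,A)$. For $\alpha\in[0,1]$ and a finite family $\CF$ of patterns, define
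\begin{align*}
m_\Phi(\alpha,p)&:=\min\{t_\Phi(A)\colon A\subseteq\F_p,\ |A|\geq\alpha p\},\\
d_\CF(p)&:=\max\{|A|/p\colon A\subseteq\F_p,\ t_\Phi(A)=0\text{ for all }\Phi\in\CF\}.
\end{align*}

\begin{CP}
Do $m_\Phi(\alpha,p)$ and $d_\CF(p)$ converge as $p\to\infty$ through the primes?
\end{CP}

Beyond the linear systems of finite complexity, the answer is known when an asymptotic formula is available. This is the case for linearly independent polynomials, by a theorem of Peluse~\cite{Peluse}, and for certain progressions whose counts Kuca~\cite{Kuca21} reduced to linear ones. To our knowledge, the problem was open for general polynomial progressions, and also for general linear systems containing proportional forms. We answer it for all patterns.

\begin{maintheorem}\label{T:A}
For every pattern $\Phi$, the numbers $m_\Phi(\alpha,p)$ converge as $p\to\infty$ through the primes, uniformly in $\alpha\in[0,1]$. For every finite family $\CF$ of patterns, the numbers $d_\CF(p)$ converge as well.
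\end{maintheorem}

The assumption $a_i\neq0$ cannot simply be dropped. The largest set avoiding the one-term configuration $(y^3)$ is empty when $p\equiv2\pmod3$, and has density close to $2/3$ when $p\equiv1\pmod3$.

Theorem~\ref{T:A} follows from two results. The first says that all large prime fields realize approximately the same pattern statistics.

\begin{maintheorem}[Transference]\label{T:B}
For every finite family $\CF$ of patterns and every $\ve>0$ there is $p_0$ with the following property. If $p,q\geq p_0$ are primes and $A\subseteq\F_p$, then there is $B\subseteq\F_q$ such that $|t_\Phi(A)-t_\Phi(B)|\leq\ve$ for all $\Phi\in\CF$.
\end{maintheorem}

The second extends the arithmetic removal lemma to polynomial patterns. That lemma was proved by Green~\cite{Green} for one linear equation, and by Kr\'al', Serra, and Vena~\cite{KSV} and Shapira~\cite{Shapira} for linear systems.

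\begin{maintheorem}[Removal]\label{T:C}
For every pattern $\Phi$ and every $\ve>0$ there is $\delta>0$ with the following property. If $p$ is prime and $A_1,\ldots,A_k\subseteq\F_p$ satisfy $t_\Phi(A_1,\ldots,A_k)\leq\delta$, then there are $A_i'\subseteq A_i$ with $|A_i\setminus A_i'|\leq\ve p$ and $t_\Phi(A_1',\ldots,A_k')=0$.
\end{maintheorem}

Bergelson, Leibman, and Lesigne~\cite{BLL} showed that a polynomial progression occurs in all dense sets of integers exactly when the polynomials have a common root modulo every integer. In prime fields much less is needed.

\begin{corollary*}
Let $\Phi=(x+P_1(y),\ldots,x+P_k(y))$, and suppose that $P_1,\ldots,P_k$ have a common zero in $\C^m$. Then $\lim_{p\to\infty}m_\Phi(\alpha,p)>0$ for every $\alpha>0$.
\end{corollary*}

Thus dense sets contain many copies of~\eqref{E:gauss} also when $p\equiv3\pmod4$, and the optimal proportion is asymptotically the same in both residue classes.

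Some hypothesis is necessary in the corollary. The terms $z_1,\ldots,z_4$ of the progression $(x,\,x+y,\,x+2y,\,x+y^2+1)$ satisfy $z_1^2-2z_2^2+z_3^2+2z_1-2z_4=-2$. For large $p$ and $b=\lfloor p/4\rfloor$, this progression is therefore avoided by
\[
\{z\in\F_p\colon \|bz/p\|<1/20,\ \|bz^2/p\|<1/20\},
\]
a set whose density tends to $1/100$.

Our arguments use compactness. They give neither the values of the limits nor a rate of convergence.

\subsection*{Notation}
\begin{itemize}
\item $[N]:=\{1,\ldots,N\}$, and $\|t\|$ is the distance from $t$ to $\Z$.
\item $\E$ denotes both averages over finite sets and conditional expectations.
\item $\Aff$ is the group of maps $z\mapsto uz+v$ with $u,v\in\Q$ and $u\neq0$. Each of its elements permutes $\F_p$ for all large $p$.
\item Groups: $G,H,L$. Lie algebras: $\mathfrak g,\mathfrak h$. Lattices: $\Gamma$. Logarithmic derivatives: $\omega$.
\end{itemize}

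\section{Overview of the proof}

In this section we reduce the main results to Theorems~\ref{T:B} and~\ref{T:C}, and describe the ideas behind these two theorems.

\subsection{First reductions}\label{SS:reduce}

\begin{proof}[Proof of Theorem~\ref{T:A} assuming Theorems~\ref{T:B} and~\ref{T:C}]
Let $\ve>0$ and let $p,q$ be large primes. The pattern $(x)$ measures the density of a set, and we include it whenever we apply Theorem~\ref{T:B}.

Let $A\subseteq\F_p$ attain $m_\Phi(\alpha,p)$. Theorem~\ref{T:B} gives $B\subseteq\F_q$ with $|B|\geq(\alpha-\ve)q$ and $t_\Phi(B)\leq t_\Phi(A)+\ve$. Adding one element to $B$ increases $t_\Phi(B)$ by at most $k/q$. Hence $m_\Phi(\alpha,q)\leq m_\Phi(\alpha,p)+(2k+1)\ve$.

Now let $A\subseteq\F_p$ attain $d_\CF(p)$. Theorem~\ref{T:B} gives $B\subseteq\F_q$ with $|B|\geq(d_\CF(p)-\ve)q$ and with all $t_\Phi(B)$, $\Phi\in\CF$, as small as we wish. By Theorem~\ref{T:C}, deleting at most $\ve q$ elements of $B$ makes all these counts zero. Hence $d_\CF(q)\geq d_\CF(p)-2\ve$.

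Since $p$ and $q$ can be interchanged, both sequences are Cauchy.
\end{proof}

\begin{proof}[Proof of the Corollary]
By the Nullstellensatz, the $P_i$ have a common zero over a number field $\Q(\theta)$. The minimal polynomial of $\theta$ has a root modulo infinitely many primes, so the $P_i$ have a common zero modulo infinitely many primes $q$. For these primes $d_{\{\Phi\}}(q)=0$, and so $d_{\{\Phi\}}(p)\to0$ by Theorem~\ref{T:A}. Let $\delta$ be given by Theorem~\ref{T:C} for $\ve=\alpha/(2k)$. If $m_\Phi(\alpha,p)\leq\delta$, then $d_{\{\Phi\}}(p)\geq\alpha/2$, and this fails for all large $p$.
\end{proof}

Next, we separate the terms of a pattern that are affine images of one another. A \emph{reduced progression} is a tuple $(\psi_1,\ldots,\psi_\ell)$ with $\psi_j(x,y)=x+Q_j(y)$, where $Q_1,\ldots,Q_\ell\in\Z[y]$ are distinct and vanish at $0$. Given a pattern $\Phi$, put $a:=a_1\cdots a_k$, and let $Q_1,\ldots,Q_\ell$ be the distinct polynomials among the $(a/a_i)(P_i-P_i(0))$. Then there is a surjection $i\mapsto j(i)$ such that
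\begin{equation}\label{E:reduce}
\phi_i(x/a,y)=\sigma_i\big(\psi_{j(i)}(x,y)\big),\qquad \sigma_i(z):=\frac{a_i}{a}z+P_i(0).
\end{equation}
For $p\nmid a$ it follows that
\begin{equation}\label{E:Ej}
t_\Phi(A_1,\ldots,A_k)=\E_{x,y}\prod_{j=1}^\ell\one_{E_j}(\psi_j(x,y)),\qquad E_j:=\bigcap_{i\colon j(i)=j}\sigma_i^{-1}A_i.
\end{equation}

\subsection{The main ingredients}
Averages along reduced progressions are controlled by Gowers norms. By the inverse theorem, the sets $E_j$ can then be replaced by nilsequences $F(g(x)\Gamma)$ of period $p$. As in~\cite{CS14}, the task is to find a nilsequence of period $q$ with the same distribution along the pattern.

For linear systems, Candela and Sisask rely on a counting lemma in which this distribution depends only on a filtration of the underlying group. Polynomial patterns see more than the filtration, as Kuca observed~\cite{Kuca23}. For instance, the distribution of $(\alpha x,\beta x^2)\in(\R/\Z)^2$ along $(x,\,x+y,\,x+2y,\,x+y^2)$ depends on whether $\alpha=\beta$. We must therefore preserve relations between coefficients of different degrees. At the same time we must solve the equations expressing periodicity, which are non-linear in the usual coordinates.

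\subsubsection{Logarithmic derivatives}
We handle both requirements by passing from a polynomial map $g\colon\R\to G$ to $\omega:=g^{-1}g'$. The map $g$ has period $q$ as soon as the coefficients of $\omega$ lie in $(M/q)\Z$, where $M$ does not depend on $q$ (Lemma~\ref{L:period}). Conversely, every periodic sequence has a representative of this kind with bounded coefficients (Proposition~\ref{P:normal}).

\begin{example}
In the Heisenberg group,
\[
\omega(t)=\begin{pmatrix}0&\alpha&0\\0&0&2\beta t\\0&0&0\end{pmatrix}
\quad\text{corresponds to}\quad
g(t)=\begin{pmatrix}1&\alpha t&\frac23\alpha\beta t^3\\0&1&\beta t^2\\0&0&1\end{pmatrix}.
\]
The entries of $g(n)^{-1}g(n+q)$ above the diagonal are $\alpha q$, $\beta q(2n+q)$, and $\alpha\beta q^2(n+\frac23q)$. They are integers if $\alpha,\beta\in(3/q)\Z$. The cubic term of $g$, whose coefficient may have denominator $q^2$, is supplied by the differential equation.
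\end{example}

Moreover, the condition that the orbit along a pattern lie in a translate of a given subnilmanifold is implied by \emph{affine} equations in $\omega$. Changing the prime then amounts to moving a point of a rational affine space to a nearby point with denominator $q$. This is done in Theorem~\ref{T:change}. We never identify the subnilmanifold. Instead we use that it is the same for generic members of a family, an idea found in work of Leibman~\cite{Leibman} and of Frantzikinakis and Sclosa~\cite{FS}.

\subsubsection{From nilsequences back to sets}
For Theorem~\ref{T:B}, the points $\sigma_iz$ in~\eqref{E:reduce} cannot be placed in $B$ independently of one another. We sample $B$ in large blocks along the orbits of the amenable group $\Aff$.

For Theorem~\ref{T:C}, we use that \emph{every} copy of the pattern is mapped into the limiting subnilmanifold. There we apply the Lebesgue density theorem, as Elek and Szegedy~\cite{ES} did for hypergraphs.

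\subsection{Beyond one dimension}
For a map $g$ on $\R^d$, the logarithmic derivatives $\omega_l=g^{-1}\partial_lg$ satisfy $\partial_1\omega_2-\partial_2\omega_1+[\omega_1,\omega_2]=0$. These equations are quadratic, and their solvability modulo $q$ may depend on $q$. Our method therefore does not answer the following question.

\begin{problem}
Let $S\subseteq\Z^d$ be finite and $\alpha\in(0,1)$. Does the least proportion of the sets $x+yS$, with $x\in\F_p^d$ and $y\in\F_p$, contained in a subset of $\F_p^d$ of density at least $\alpha$ converge as $p\to\infty$?
\end{problem}

\section{Preliminaries}

\subsection{Nilmanifolds and polynomial maps}
For the facts in this subsection see~\cite[Chapter~5]{CG} and~\cite[Chapter~II]{Rag}. A \emph{nilmanifold} is a quotient $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a discrete cocompact subgroup.

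\subsubsection{Coordinates}
We fix a Malcev basis $X_1,\ldots,X_e$ of $\mathfrak g$. Every element of $G$ is uniquely of the form $\exp(t_1X_1)\cdots\exp(t_eX_e)$, and it lies in $\Gamma$ exactly when the \emph{coordinates} $t_1,\ldots,t_e$ are integers. For each $j$ the vectors $X_j,\ldots,X_e$ span an ideal; in particular $X_e$ is central. We regard $G$ as a group of unipotent matrices in such a way that the $X_i$ have rational entries. Matrix entries and coordinates are then rational polynomials in one another.

\subsubsection{Polynomial maps}
A map $h\colon\R^r\to G$ is \emph{polynomial} if its coordinates are polynomials, and \emph{rational} if they have rational coefficients. Its degree is the largest of their degrees. A family of polynomial maps is \emph{bounded} if the degrees and the coefficients are bounded. These notions are stable under pointwise products and inverses. Clearing denominators shows that
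\begin{equation}\label{E:clear}
\text{if $\gamma$ is rational and $\gamma(0)=1_G$, then $\gamma(M\Z^r)\subseteq\Gamma$ for some $M\in\N$.}
\end{equation}
We call $h$ \emph{$p$-periodic} if $h(n+pv)\Gamma=h(n)\Gamma$ for all $n,v\in\Z^r$. In this case $h(n)\Gamma$ is defined for $n\in\F_p^r$.

\subsubsection{Rational subgroups}
A connected closed subgroup $H\leq G$ is \emph{rational} if its Lie algebra is spanned by rational combinations of the $X_i$. Then $H\Gamma/\Gamma\cong H/(H\cap\Gamma)$ is a compact submanifold of $G/\Gamma$, and $H$ is the connected component of $1_G$ in $H\Gamma$. The unique $H$-invariant probability measure on $H\Gamma/\Gamma$ is its \emph{Haar measure}.

A \emph{horizontal character} of $H$ is a continuous homomorphism $\eta\colon H\to\R$ with $\eta(H\cap\Gamma)\subseteq\Z$. There are countably many. The kernel of a non-zero one is a rational subgroup of codimension one in $H$.

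\subsection{Equidistribution}
We use the following form of the theorem of Green and Tao~\cite[Theorem~8.6]{GT}, for cubes; see also the erratum to that paper. To match their setting, note that polynomial maps of degree at most $d$ are adapted to the filtration that repeats each term of the lower central series sufficiently often.

\begin{theorem}\label{T:GT}
Let $G/\Gamma$ be a nilmanifold, $F\in C(G/\Gamma)$, $d,r\in\N$, and $\delta>0$. There are $C>0$ and a finite set $\Xi$ of non-zero horizontal characters of $G$ with the following property. If $h\colon\R^r\to G$ is polynomial of degree at most $d$ and
\[
\Big|\E_{n\in[N]^r}F(h(n)\Gamma)-\int_{G/\Gamma}F\Big|\geq\delta,
\]
then for some $\eta\in\Xi$ every non-constant coefficient $c$ of $\eta\circ h$ satisfies $\|c\|\leq C/N$.
\end{theorem}

\subsection{The periodic inverse theorem}
For the Gowers norms $\|\cdot\|_{U^s}$ on $\F_p$ see~\cite[Chapter~11]{TV}. The following periodic form of the inverse theorem of Green, Tao, and Ziegler~\cite{GTZ} was proved by Manners~\cite{Manners} and by Candela and Szegedy~\cite{CSz}.

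\begin{theorem}\label{T:inverse}
For $s\in\N$ and $\delta>0$ there are $c,C>0$ and a finite set of nilmanifolds with the following property. Let $p$ be a sufficiently large prime, and let $f\colon\F_p\to\C$ satisfy $|f|\leq1$ and $\|f\|_{U^s}\geq\delta$. Then there are a nilmanifold $G/\Gamma$ in this set, a $p$-periodic polynomial map $g\colon\R\to G$ of degree at most $C$, and a $C$-Lipschitz function $F$ on $G/\Gamma$ with $|F|\leq1$, such that $|\E_{x\in\F_p}f(x)F(g(x)\Gamma)|\geq c$.
\end{theorem}

\subsection{Ultraproducts}
We fix a non-principal ultrafilter on $\N$. A statement holds \emph{for most $\nu$} if it holds on a member of the ultrafilter, and $\lim_\nu$ is the limit along the ultrafilter.

Given primes $p_\nu\to\infty$, let $\bF$ be the ultraproduct of the fields $\F_{p_\nu}$. We write $\mu$ for the Loeb probability measure on $\bF$, and also for that on $\bF^r$; see~\cite{ES}. If $f_\nu\colon\F_{p_\nu}^r\to\C$ are uniformly bounded, then $f(x):=\lim_\nu f_\nu(x_\nu)$ is measurable and $\int f\,d\mu=\lim_\nu\E f_\nu$. The ultraproduct of a sequence of subsets is called an \emph{internal set}. The elements of $\Aff$ preserve $\mu$, and so do the maps $\psi_j\colon\bF^{m+1}\to\bF$ of a reduced progression.

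\section{Periodic polynomial maps}

In this section we parametrize periodic polynomial maps by their logarithmic derivatives.

\subsection{A criterion for periodicity}
Let $W_d$ be the space of polynomial maps $\R\to\mathfrak g$ of degree at most $d$. Let $\CL_d\subseteq W_d$ be the lattice of the maps $\sum_ib_i(t)X_i$ with $b_i\in\Z[t]$. For $\omega\in W_d$, let $g_\omega\colon\R\to G$ be the solution of
\[
g_\omega'=g_\omega\,\omega,\qquad g_\omega(0)=1_G.
\]
It is given by the series of iterated integrals
\[
g_\omega(t)=1+\sum_{j\geq1}\int_0^t\int_0^{t_j}\cdots\int_0^{t_2}\omega(t_1)\cdots\omega(t_j)\,dt_1\cdots dt_j,
\]
which terminates by nilpotency. Hence $(\omega,t)\mapsto g_\omega(t)$ is a rational polynomial map, where we use a basis of $\CL_d$ as coordinates on $W_d$.

\begin{lemma}\label{L:period}
There is $M_0=M_0(G/\Gamma,d)\in\N$ such that, for every $q\in\N$ and every $\omega\in(M_0/q)\CL_d$, the map $g_\omega$ is $q$-periodic.
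\end{lemma}

\begin{proof}
Apply~\eqref{E:clear} to the map $\theta\mapsto g_\theta(1)$. We get $M_0$ such that $g_\theta(1)\in\Gamma$ for all $\theta\in M_0\CL_d$. Let $n\in\Z$. The map $t\mapsto g_\omega(n)^{-1}g_\omega(n+qt)$ equals $1_G$ at $t=0$, and its logarithmic derivative is $\theta(t):=q\,\omega(n+qt)$. Since $\theta\in M_0\CL_d$, we obtain $g_\omega(n)^{-1}g_\omega(n+q)=g_\theta(1)\in\Gamma$.
\end{proof}

\subsection{A normal form}
For the converse we begin with the abelian case.

\begin{lemma}\label{L:abelian}
For every $d$ there is $D\in\N$ with the following property. If $Q\in\R[t_1,\ldots,t_r]$ has degree at most $d$, vanishes at $0$, and is $p$-periodic modulo $1$ on $\Z^r$, then $DpQ$ has integer coefficients.
\end{lemma}

\begin{proof}
Fix $l\in[r]$, and let $\Delta$ be the increment of $Q$ when $t_l$ is increased by $p$. The polynomial $\Delta$ is integer valued, so $d!\,\Delta$ has integer coefficients. Since $\Delta=(e^{p\partial_l}-1)Q$, we have
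\[
p\,\partial_lQ=\sum_{j=0}^d\frac{B_j}{j!}(p\,\partial_l)^j\Delta,
\]
where the $B_j$ are the Bernoulli numbers. So the coefficients of all the $p\,\partial_lQ$ have a common denominator depending only on $d$. As $Q(0)=0$, the same is true of $pQ$.
\end{proof}

\begin{proposition}[Normal Form]\label{P:normal}
Let $G/\Gamma$ be a nilmanifold and $d\in\N$. There is $d'\in\N$ such that for every $M\in\N$ there is $C>0$ with the following property. Let $p>C$ be prime, and let $g\colon\R\to G$ be a $p$-periodic polynomial map of degree at most $d$ with $g(0)=1_G$. Then there is $\omega\in(M/p)\CL_{d'}$, with coefficients bounded by $C$, such that $g(n)\Gamma=g_\omega(n)\Gamma$ for all $n\in\Z$.
\end{proposition}

\begin{proof}
We use induction on $e=\dim G$, the case $e=0$ being trivial. Let $Z:=\exp(\R X_e)$, and let $d_1$ be the degree given by the induction hypothesis for $G/Z$ with the lattice $\Gamma Z/Z$. We may replace $M$ by a multiple, so we assume that $M_0(G/\Gamma,d_1)$ divides $M$.

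The induction hypothesis gives $\omega_1\in(M/p)\CL_{d_1}$, with bounded coefficients and involving only $X_1,\ldots,X_{e-1}$, such that $g(n)Z\Gamma=g_{\omega_1}(n)Z\Gamma$ for all $n\in\Z$. The degree of $g_{\omega_1}^{-1}g$ is at most some $d_2$ that does not depend on $M$. Its first $e-1$ coordinates take integer values on $\Z$. Let $Q$ be its last coordinate. Then $Q(0)=0$, and since $X_e$ is central,
\[
g(n)\Gamma=\exp(Q(n)X_e)\,g_{\omega_1}(n)\Gamma\qquad(n\in\Z).
\]
The map $g$ is $p$-periodic by assumption, and $g_{\omega_1}$ is $p$-periodic by Lemma~\ref{L:period}. A central element that fixes a point of $G/\Gamma$ lies in $\Gamma$. Hence $Q$ is $p$-periodic modulo $1$, and Lemma~\ref{L:abelian} gives $DpQ\in\Z[t]$.

For $p>DM$, choose an integer $\kappa$ with $\kappa\equiv1\pmod p$ and $\kappa\equiv0\pmod{DM}$. The polynomial $Q(\kappa t)$ has coefficients in $(M/p)\Z$ and agrees with $Q$ modulo $1$ on $\Z$. Reducing its coefficients modulo $M$ gives a polynomial $R$ that has the same two properties, vanishes at $0$, and has coefficients in $[0,M)$. Put $\omega:=\omega_1+R'X_e$. Then $g_\omega=\exp(RX_e)g_{\omega_1}$, and the proposition holds with $d':=\max(d_1,d_2)$.
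\end{proof}

\subsection{Nilfactors}
Fix primes $p_\nu\to\infty$, with ultraproduct $\bF$.

\begin{definition}
Let $g_\nu\colon\R\to G$ be a bounded family of $p_\nu$-periodic polynomial maps with $g_\nu(0)=1_G$, and put $\pi_\nu(x):=g_\nu(x)\Gamma$ for $x\in\F_{p_\nu}$. We call the map $\pi\colon\bF\to G/\Gamma$ given by $\pi(x):=\lim_\nu\pi_\nu(x_\nu)$ a \emph{nilfactor}. We denote by $\CZ$ the $\sigma$-algebra on $\bF$ generated by all nilfactors.
\end{definition}

A pair of nilfactors is a nilfactor with values in the product nilmanifold. So the functions $F\circ\pi$, with $\pi$ a nilfactor and $F$ continuous, form an algebra that is dense in $L^1(\CZ)$.

\begin{lemma}\label{L:translate}
Let $g_\nu\colon\R\to G$ be $p_\nu$-periodic polynomial maps of bounded degree. Then there are $a\in G$ and a nilfactor $\pi$ such that $\lim_\nu g_\nu(x_\nu)\Gamma=a\,\pi(x)$ for all $x\in\bF$. In particular, the composition of a nilfactor with an element of $\Aff$ is a translate of a nilfactor, and $\CZ$ is invariant under $\Aff$.
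\end{lemma}

\begin{proof}
Write $g_\nu(0)=a_\nu\gamma_\nu$, with $\gamma_\nu\in\Gamma$ and $a_\nu$ in a fixed compact set. Apply Proposition~\ref{P:normal} to $a_\nu^{-1}g_\nu\gamma_\nu^{-1}$, and put $a:=\lim_\nu a_\nu$. For the second claim, an element of $\Aff$ acts on $\F_{p_\nu}$ as $x\mapsto u_\nu x+v_\nu$ with $u_\nu,v_\nu\in\Z$, and $g_\nu(u_\nu t+v_\nu)$ is again $p_\nu$-periodic.
\end{proof}

\section{Changing the prime}

In this section we describe the limit distributions of periodic polynomial maps, and show that they do not depend on the sequence of primes.

\subsection{Limit distributions}
Let $h_\nu\colon\R^r\to G$ be a bounded family of $p_\nu$-periodic polynomial maps with $h_\nu(0)=1_G$. An \emph{envelope} of $(h_\nu)$ is a pair $(H,\gamma)$ in which $H$ is a rational subgroup, $\gamma\colon\R^r\to G$ is a rational polynomial map with $\gamma(0)=1_G$, and
\[
u_\nu:=h_\nu\gamma^{-1}
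\]
takes values in $H$ for most $\nu$. We stress that $\gamma$ does not depend on $\nu$. The envelope is \emph{tight} if, for every non-zero horizontal character $\eta$ of $H$ and every $R\in\Q[t_1,\ldots,t_r]$, we have $\eta\circ u_\nu\neq R$ for most $\nu$.

The next lemma is a version for bounded families of the factorization theorem of~\cite{GT}; see also~\cite{CS14} for periodic factorizations.

\begin{lemma}\label{L:envelope}
Let $(h_\nu)$ be as above.
\begin{enumerate}
\item[(i)] A tight envelope exists.
\item[(ii)] If $(H,\gamma)$ is an envelope, then for most $\nu$ we have $h_\nu(n)\Gamma\in H\Gamma/\Gamma$ for all $n\in\Z^r$.
\item[(iii)] If $(H,\gamma)$ is tight, then for every $F\in C(G/\Gamma)$,
\[
\lim_\nu\E_{n\in\F_{p_\nu}^r}F(h_\nu(n)\Gamma)=\int_{H\Gamma/\Gamma}F.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The pair $(G,1_G)$ is an envelope. Choose an envelope $(H,\gamma)$ with $\dim H$ minimal, and suppose that it is not tight. Then $\eta\circ u_\nu=R$ for most $\nu$, for some $\eta$ and $R$ as above, and $R(0)=0$. Choose a rational $X\in\mathfrak h$ with $\eta(\exp X)=1$. The map $u_\nu\exp(-RX)$ takes values in $\ker\eta$ for most $\nu$. So $(\ker\eta,\exp(RX)\gamma)$ is an envelope, a contradiction.

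(ii) By~\eqref{E:clear} there is $M$ with $\gamma(M\Z^r)\subseteq\Gamma$. Then
\begin{equation}\label{E:hu}
h_\nu(Mn)\Gamma=u_\nu(Mn)\Gamma\qquad(n\in\Z^r).
\end{equation}
For $p_\nu>M$, the set $M\Z^r$ meets every residue class modulo $p_\nu$, and the claim follows from periodicity.

(iii) Suppose that for most $\nu$ the average differs from the integral by at least $\delta>0$. We write $p=p_\nu$. For each $\lambda\in[p-1]$, the map $n\mapsto\lambda Mn$ permutes $\F_p^r$. By~\eqref{E:hu}, the average therefore equals $\E_{n\in[p]^r}F(u_\nu(\lambda Mn)\Gamma)$.

Apply Theorem~\ref{T:GT} on $H/(H\cap\Gamma)$ to each of the maps $t\mapsto u_\nu(\lambda Mt)$. As $\Xi$ is finite, there is one $\eta\in\Xi$ that, for most $\nu$, satisfies the conclusion for at least $(p-1)/|\Xi|$ values of $\lambda$.

By~\eqref{E:hu}, the polynomial $Q_\nu(t):=\eta(u_\nu(Mt))$ is $p$-periodic modulo $1$. By Lemma~\ref{L:abelian}, its coefficients have the form $b/(Dp)$ with $b\in\Z$. Consider such a coefficient of a monomial of degree $j\geq1$. For each of the above values of $\lambda$ we have
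\[
\|\lambda^jb/p\|\leq DC/p.
\]
If $p\nmid b$, this inequality has at most $j(2DC+1)$ solutions $\lambda\in[p-1]$. Hence $p\mid b$ when $p$ is large, and so $DQ_\nu$ has integer coefficients for most $\nu$.

The family $(Q_\nu)$ is bounded, so there are only finitely many possibilities for $Q_\nu$. Thus $\eta\circ u_\nu$ equals a fixed rational polynomial for most $\nu$, contrary to tightness.
\end{proof}

\begin{corollary}\label{C:law}
Let $\pi\colon\bF\to G/\Gamma$ be a nilfactor, and let $\psi_1,\ldots,\psi_\ell\in\Z[t_1,\ldots,t_r]$ vanish at $0$. Then the law of $(\pi\circ\psi_j)_{j\leq\ell}$ is the Haar measure on $Y=H\Gamma^\ell/\Gamma^\ell$ for some rational subgroup $H\leq G^\ell$. Moreover, for most $\nu$ we have $(\pi_\nu(\psi_j(n)))_{j\leq\ell}\in Y$ for all $n\in\F_{p_\nu}^r$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{L:envelope} to $h_\nu:=(g_\nu\circ\psi_j)_{j\leq\ell}$.
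\end{proof}

\subsection{The transfer theorem}
The following result is the core of the paper. It makes no assumption on the polynomials, or on the relative sizes of $p_\nu$ and $q_\nu$.

\begin{theorem}[Change of Prime]\label{T:change}
Let $p_\nu,q_\nu\to\infty$ be primes. Let $\pi\colon\bF\to G/\Gamma$ be a nilfactor on the ultraproduct of the $\F_{p_\nu}$, and let $\phi_1,\ldots,\phi_k\in\Q[t_1,\ldots,t_r]$. Then there are maps $\tilde\pi_\nu\colon\F_{q_\nu}\to G/\Gamma$ such that, for every continuous $F$ on $(G/\Gamma)^k$,
\[
\lim_\nu\E_{n\in\F_{q_\nu}^r}F\big(\tilde\pi_\nu(\phi_1(n)),\ldots,\tilde\pi_\nu(\phi_k(n))\big)=\int_{\bF^r}F(\pi\circ\phi_1,\ldots,\pi\circ\phi_k)\,d\mu.
\]
\end{theorem}

\begin{proof}
We divide the proof into five parts.

\smallskip
\textit{1. Normalization.} Let $c$ be a common denominator of the $\phi_i$. By Lemma~\ref{L:translate}, $\pi(x/c)=a\,\pi_0(x)$ for some $a\in G$ and some nilfactor $\pi_0$. If the maps $\tilde\pi_{0,\nu}$ work for $\pi_0$ and the polynomials $c\phi_i$, then the maps $x\mapsto a\,\tilde\pi_{0,\nu}(cx)$ work for $\pi$ and the $\phi_i$. So we may assume that the $\phi_i$ have integer coefficients.

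By Proposition~\ref{P:normal}, there is $d$ such that, with $M:=M_0(G/\Gamma,d)$, we have $\pi_\nu(x)=g_{\omega_\nu}(x)\Gamma$ for a bounded sequence $\omega_\nu\in(M/p_\nu)\CL_d$ and all large $\nu$. For $\omega\in W_d$, define $b(\omega)\in G^k$ and $h_\omega\colon\R^r\to G^k$ by
\[
b(\omega):=\big(g_\omega(\phi_i(0))\big)_{i\leq k},\qquad h_\omega(t):=b(\omega)^{-1}\big(g_\omega(\phi_i(t))\big)_{i\leq k}.
\]
Then $h_\omega(0)=1$, and $h_\omega$ is $q$-periodic whenever $g_\omega$ is. Let $(H,\gamma)$ be a tight envelope of $(h_{\omega_\nu})$, and put
\[
u_\omega:=h_\omega\gamma^{-1},\qquad \CV:=\{\omega\in W_d\colon u_\omega(\R^r)\subseteq H\}.
\]
Thus $\omega_\nu\in\CV$ for most $\nu$.

\smallskip
\textit{2. The constraints are affine.} By the chain rule,
\begin{equation}\label{E:affine}
u_\omega^{-1}\partial_lu_\omega=\gamma\cdot\big(\partial_l\phi_i\cdot(\omega\circ\phi_i)\big)_{i\leq k}\cdot\gamma^{-1}-(\partial_l\gamma)\gamma^{-1}.
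\end{equation}
The right side is a polynomial in $t$ whose coefficients are rational affine functions of $\omega$. Since $u_\omega(0)=1$, the map $u_\omega$ takes values in $H$ exactly when~\eqref{E:affine} takes values in $\mathfrak h$ for every $l\in[r]$. Hence $\CV$ is a rational affine subspace of $W_d$.

Let $\eta$ be a non-zero horizontal character of $H$. For $\omega\in\CV$, the polynomial $\eta\circ u_\omega$ vanishes at $0$, and its partial derivatives are obtained by applying the differential of $\eta$ to~\eqref{E:affine}. So it too depends affinely on $\omega$. For $R\in\Q[t_1,\ldots,t_r]$, the set
\[
\{\omega\in\CV\colon\eta\circ u_\omega=R\}
\]
is therefore an affine subspace of $\CV$, possibly empty. By tightness it is not all of $\CV$. We list these countably many subspaces as $\CV_1,\CV_2,\ldots$, padding the list with empty sets if necessary.

\smallskip
\textit{3. An integral point.} Choose $\omega_\nu,\omega_{\nu'}\in\CV$ with $p_\nu\neq p_{\nu'}$, and integers $v,v'$ with $vp_\nu+v'p_{\nu'}=1$. Then
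\[
\omega^*:=vp_\nu\,\omega_\nu+v'p_{\nu'}\,\omega_{\nu'}\in\CV\cap M\CL_d.
\]
Since $\CV$ is rational, $\Lambda:=(\CV-\omega^*)\cap M\CL_d$ is a full lattice in the vector space $\CV-\omega^*$. For every $q\in\N$ we have
\[
\omega^*+q^{-1}\Lambda\subseteq\CV\cap(M/q)\CL_d.
\]

\smallskip
\textit{4. A generic point with denominator $q_\nu$.} Let $\lambda_1,\ldots,\lambda_s$ be a basis of $\Lambda$, and let $K:=\lceil\sqrt{q_\nu}\,\rceil$. Choose $\theta\in\omega^*+q_\nu^{-1}\Lambda$ at distance $O(1/q_\nu)$ from $\omega_\nu$. Consider the $K^s$ points
\[
\theta+q_\nu^{-1}(n_1\lambda_1+\cdots+n_s\lambda_s),\qquad n_1,\ldots,n_s\in[K].
\]
A proper affine subspace of $\CV$ contains at most a fraction $1/K$ of them. Hence one of them, say $\tilde\omega_\nu$, lies outside $\CV_1\cup\cdots\cup\CV_{K-1}$. Its distance from $\omega_\nu$ is $O(q_\nu^{-1/2})$.

\smallskip
\textit{5. Conclusion.} By Lemma~\ref{L:period}, the map $g_{\tilde\omega_\nu}$ is $q_\nu$-periodic. Put $\tilde\pi_\nu(x):=g_{\tilde\omega_\nu}(x)\Gamma$. The family $(h_{\tilde\omega_\nu})$ is bounded and $q_\nu$-periodic. By part~4, the pair $(H,\gamma)$ is a tight envelope of it. Moreover, $b(\omega_\nu)$ and $b(\tilde\omega_\nu)$ have the same limit $b\in G^k$. We now apply Lemma~\ref{L:envelope}(iii), once for $(p_\nu)$ and once for $(q_\nu)$. Both sides of the asserted identity equal the integral of $z\mapsto F(bz)$ over $H\Gamma^k/\Gamma^k$.
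\end{proof}

\section{The characteristic factor}

In this section we show that $\CZ$ controls averages along reduced progressions. The first lemma is a standard application of Bergelson's PET induction~\cite{PET}; compare~\cite{Peluse}. We give the proof because we need uniformity in the coefficients.

\begin{lemma}\label{L:PET}
For $\ell,d\in\N$ there are $s\in\N$ and $c,C>0$ with the following property. Let $p>d$ be prime. Let $R_1,\ldots,R_\ell\in\F_p[t]$ be non-constant polynomials with non-constant differences, such that $\deg R_j\leq\deg R_1\leq d$ for all $j$. Then, for all $f_j\colon\F_p\to[-1,1]$,
\[
\E_x\Big(\E_t\prod_{j=1}^\ell f_j(x+R_j(t))\Big)^2\leq C\big(\|f_1\|_{U^s}+1/p\big)^c.
\]
\end{lemma}

\begin{proof}
Let $w_e$ be the number of distinct leading terms of degree $e$ among the $R_j$. We use induction on the \emph{weight} $(w_d,\ldots,w_1)$, ordered lexicographically, for all $\ell$ simultaneously. If $\deg R_1=1$, the claim is the generalized von Neumann inequality~\cite[Lemma~11.4]{TV}.

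Suppose that $e:=\deg R_1\geq2$. Among the $R_j$ of minimal degree choose one, $R$, with a different leading term from $R_1$ if this is possible. Expanding the square and replacing $x$ by $x-R(t)$, we write the left side as
\[
\E_h\E_{x,t}\prod_{j=1}^\ell f_j\big(x+R_j(t+h)-R(t)\big)\,f_j\big(x+R_j(t)-R(t)\big).
\]
For each $j$, the polynomial $R_1(t+h)-R_j(t)$ has degree at least $e-1\geq1$ for all but at most one $h$. We discard these exceptional values of $h$, at a cost of $\ell/p$.

For the remaining $h$, the polynomial $R_1(t+h)-R(t)$ is non-constant, and so is its difference with each of the other $2\ell-1$ polynomials. It also has maximal degree among them. This is clear if its degree is $e$. Otherwise all the $R_j$ have the same leading term, by the choice of $R$, and then all the new polynomials have degree at most $e-1$.

Merge the factors whose polynomials differ by constants, and remove the factor that does not depend on $t$ by the Cauchy--Schwarz inequality. We are left with a family as in the lemma, with at most $2\ell$ members, whose first function is still $f_1$. Its weight is smaller: the entries for degrees above $\deg R$ are unchanged, and the entry for $\deg R$ has dropped by one. Only finitely many weights can arise in this way, and the Gowers norms increase with $s$. So the induction hypothesis gives the claim.
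\end{proof}

\begin{proposition}\label{P:char}
Let $(\psi_1,\ldots,\psi_\ell)$ be a reduced progression, and let $E_1,\ldots,E_\ell\subseteq\bF$ be internal sets. Then
\[
\int\prod_{j=1}^\ell\one_{E_j}\circ\psi_j\,d\mu=\int\prod_{j=1}^\ell\E(\one_{E_j}\mid\CZ)\circ\psi_j\,d\mu.
\]
\end{proposition}

\begin{proof}
We may assume that $\ell\geq2$. We first claim that there are $s$ and $c>0$ such that, for large $p$, every $i\in[\ell]$, and all $f_j\colon\F_p\to[-1,1]$,
\begin{equation}\label{E:GvN}
\E_{x,y}\prod_{j=1}^\ell f_j(x+Q_j(y))=O\big((\|f_i\|_{U^s}+1/p)^c\big).
\end{equation}
Write $y=u+tv$, where $u,v\in\F_p^m$ and $t\in\F_p$ are independent and uniform. For all but a proportion $O(1/p)$ of the vectors $v$, the top homogeneous part of each difference $Q_j-Q_{j'}$, $j\neq j'$, is non-zero at $v$. For such $v$, these differences keep their degrees as polynomials in $t$. Choose $j_0\neq i$ for which $\deg(Q_i-Q_{j_0})$ is largest. Then $\deg(Q_j-Q_{j_0})\leq\deg(Q_i-Q_{j_0})$ for all $j$. Replace $x$ by $x-Q_{j_0}(u+tv)$, remove $f_{j_0}$ by the Cauchy--Schwarz inequality, and apply Lemma~\ref{L:PET}. This proves~\eqref{E:GvN}.

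Let $\delta>0$, and let $c_0\leq\delta$ be a correlation constant provided by Theorem~\ref{T:inverse} for $s$ and $\delta$. Choose a nilfactor $\pi$ and continuous functions $F_j$ with values in $[0,1]$ such that
\begin{equation}\label{E:approx}
\|\E(\one_{E_j}\mid\CZ)-F_j\circ\pi\|_{L^1}<c_0\qquad(j\in[\ell]).
\end{equation}
Let $E_j$ be the ultraproduct of the sets $E_{j,\nu}$. We claim that $\|\one_{E_{j,\nu}}-F_j\circ\pi_\nu\|_{U^s}<\delta$ for most $\nu$. Otherwise Theorem~\ref{T:inverse}, the Arzel\`a--Ascoli theorem, and Lemma~\ref{L:translate} give a $\CZ$-measurable function $f$ with $|f|\leq1$ and $|\int(\one_{E_j}-F_j\circ\pi)f\,d\mu|\geq c_0$. This contradicts~\eqref{E:approx}.

By~\eqref{E:GvN} and~\eqref{E:approx}, both sides of the asserted identity are within $O(\delta^c+\delta)$ of $\int\prod_jF_j\circ\pi\circ\psi_j\,d\mu$. Letting $\delta\to0$ completes the proof.
\end{proof}

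\section{Proof of the removal lemma}

We fix a reduced progression $(\psi_1,\ldots,\psi_\ell)$. For a nilfactor $\pi$ we write $\Pi:=(\pi\circ\psi_1,\ldots,\pi\circ\psi_\ell)$.

\subsection{Relative independence}
The next lemma lets us work on a single nilmanifold. It uses the observation that a connected subnilmanifold containing the diagonal is invariant under the diagonal subgroup, which appears in the proof of the Goursat-type lemma of Frantzikinakis and Sclosa~\cite{FS}.

\begin{lemma}\label{L:relind}
Let $\pi$ be a nilfactor, let $f\in L^\infty(\CZ)$, and let $j\in[\ell]$. Then
\[
\E(f\circ\psi_j\mid\Pi)=\E(f\mid\pi)\circ\psi_j.
\]
\end{lemma}

\begin{proof}
By density, we may assume that $f=F\circ\pi'$ for a nilfactor $\pi'=(\pi,\pi_1)$ with values in $G'/\Gamma'=G/\Gamma\times G_1/\Gamma_1$. We denote by $\kappa$ the projection $G'\to G$, and also the maps it induces on quotients and powers.

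By Corollary~\ref{C:law}, the laws of $\pi'$ and $\Pi'$ are the Haar measures on
\[
X'=L\Gamma'/\Gamma'\qquad\text{and}\qquad Y'=H(\Gamma')^\ell/(\Gamma')^\ell,
\]
for some rational subgroups $L$ and $H$. Each coordinate projection maps $Y'$ onto $X'$, so $H\subseteq L^\ell$ by connectedness. The same corollary shows that every value of $\Pi'$ lies in $Y'$. Since $\Pi'(x,0)=(\pi'(x),\ldots,\pi'(x))$, the closed set $Y'$ contains the diagonal of $(X')^\ell$. By connectedness again, $H$ contains $(g,\ldots,g)$ for every $g\in L$.

Consider the compact space
\[
W:=\{(z,x')\in\kappa(Y')\times X'\colon z_j=\kappa(x')\},
\]
on which $H$ acts by $h\cdot(z,x'):=(\kappa(h)z,h_jx')$. This action is transitive. Indeed, we can first move $z$ to the base point. Then $x'=g\Gamma'$, with $g\in L$ and $\kappa(g)\in\Gamma$. The element $(g,\ldots,g)^{-1}\in H$ now fixes $z$ and moves $x'$ to the base point.

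Hence $W$ carries at most one $H$-invariant probability measure. The law of $(\Pi,\pi'\circ\psi_j)$ is such a measure. So is the relatively independent joining of the laws of $\Pi$ and $\pi'$ over the law of $\pi$, because all three laws are invariant and the maps between them are equivariant. The two measures therefore coincide, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{T:C}}
Suppose that the theorem fails for $\Phi$ and $\ve$. Then there is a sequence of counterexamples, in fields $\F_{p_\nu}$, whose counts are positive and tend to $0$. In particular $p_\nu\to\infty$.

Let $E_{j,\nu}$ be the sets in~\eqref{E:Ej}, and let $E_j$ be their ultraproducts. An element $z$ can be removed from $E_{j,\nu}$ by deleting $\sigma_iz$ from $A_i$ for one index $i$ with $j(i)=j$. To reach a contradiction it therefore suffices, for most $\nu$, to remove at most $\ve p_\nu$ elements from each $E_{j,\nu}$ so that the average in~\eqref{E:Ej} vanishes.

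\smallskip
\textit{1. Passing to $\CZ$.} Let $S_j:=\{\E(\one_{E_j}\mid\CZ)>0\}\in\CZ$. Then $\mu(E_j\setminus S_j)=0$. Since the counts tend to $0$, Proposition~\ref{P:char} gives
\begin{equation}\label{E:null}
\mu\big(\psi_1^{-1}S_1\cap\cdots\cap\psi_\ell^{-1}S_\ell\big)=0.
\end{equation}

\smallskip
\textit{2. Passing to one nilmanifold.} This step follows the usual treatment of inverse limits in multiple recurrence; see~\cite{FK} and~\cite[Lemma~2.1]{BLL}. Choose a nilfactor $\pi$ such that, writing $\E(\one_{S_j}\mid\pi)=s_j\circ\pi$ with $s_j$ Borel,
\[
\|\one_{S_j}-s_j\circ\pi\|_{L^1}\leq\ve/(3\ell)\qquad(j\in[\ell]).
\]
By Corollary~\ref{C:law}, the laws of $\pi$ and $\Pi$ are Haar measures on compact manifolds $X$ and $Y\subseteq X^\ell$. Let $K_j:=\{x\in X\colon s_j(x)>1-1/\ell\}$. By Markov's inequality,
\begin{equation}\label{E:Kj}
\mu(S_j\setminus\pi^{-1}K_j)\leq\ve/3.
\end{equation}
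On the event $\Pi\in K_1\times\cdots\times K_\ell$, Lemma~\ref{L:relind} shows that each event $\psi_j\notin S_j$ has conditional probability less than $1/\ell$ given $\Pi$. So there the intersection in~\eqref{E:null} has positive conditional probability. It follows that $Y\cap(K_1\times\cdots\times K_\ell)$ has measure zero in $Y$.

\smallskip
\textit{3. From a null set to the empty set.} Let $K_j^*$ be the set of Lebesgue density points of $K_j$ in $X$. It differs from $K_j$ by a null set. Each coordinate projection $Y\to X$ is an equivariant surjection between homogeneous spaces, and hence a submersion. A point of $Y\cap(K_1^*\times\cdots\times K_\ell^*)$ would thus be a density point of the preimage of each $K_j$. It would then be a density point of their intersection, which is null. Therefore
\[
Y\cap(K_1^*\times\cdots\times K_\ell^*)=\emptyset.
\]
Choose compact sets $C_j\subseteq K_j^*$ such that $K_j\setminus C_j$ has measure at most $\ve/3$. By compactness, they have open neighborhoods $U_j$ in $G/\Gamma$ with $Y\cap(U_1\times\cdots\times U_\ell)=\emptyset$.

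\smallskip
\textit{4. Conclusion.} Put $E_{j,\nu}':=E_{j,\nu}\cap\pi_\nu^{-1}U_j$. By Corollary~\ref{C:law}, for most $\nu$ every tuple $(\pi_\nu(\psi_j(x,y)))_{j\leq\ell}$ lies in $Y$. So no pair $(x,y)$ has $\psi_j(x,y)\in E_{j,\nu}'$ for all $j$. On the other hand, the ultraproduct of the $E_{j,\nu}'$ contains $E_j\cap\pi^{-1}C_j$. By~\eqref{E:Kj},
\[
\lim_\nu\frac{|E_{j,\nu}\setminus E_{j,\nu}'|}{p_\nu}\leq\mu(E_j\setminus\pi^{-1}C_j)\leq\frac{2\ve}{3}.
\]
This is the required contradiction. \qed

\section{Proof of the transference theorem}

It remains to prove Theorem~\ref{T:B}. Let $p_\nu,q_\nu\to\infty$ be primes, let $A_\nu\subseteq\F_{p_\nu}$, and let $\ve>0$. Let $k$ bound the lengths of the patterns in $\CF$. We will construct $B_\nu\subseteq\F_{q_\nu}$ such that
\begin{equation}\label{E:goal}
\lim_\nu|t_\Phi(A_\nu)-t_\Phi(B_\nu)|\leq2k\ve\qquad(\Phi\in\CF).
\end{equation}
As $\ve$ is arbitrary, this rules out a sequence of counterexamples. Let $A\subseteq\bF$ be the ultraproduct of the $A_\nu$.

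\smallskip
\textit{1. Local views of $A$.} Let $\Sigma\subseteq\Aff$ consist of the identity and of all the maps $\sigma_i$ in~\eqref{E:reduce}, for $\Phi\in\CF$. The group $\Aff$ is solvable, hence amenable. So there is a non-empty finite set $D\subseteq\Aff$ with
\[
|D\sigma\,\triangle\,D|\leq\ve|D|\qquad(\sigma\in\Sigma).
\]
Put $\Omega:=\Sigma D^{-1}$. For $T\subseteq\Omega$, let $A_T$ be the set of $w\in\bF$ for which $\{\rho\in\Omega\colon\rho w\in A\}=T$. These sets partition $\bF$. Choose a nilfactor $\pi$ and continuous functions $F_T\geq0$ with $\sum_TF_T=1$ such that
\begin{equation}\label{E:FT}
\sum_{T\subseteq\Omega}\|\E(\one_{A_T}\mid\CZ)-F_T\circ\pi\|_{L^1}\leq\ve.
\end{equation}
To obtain them, take sufficiently good strictly positive approximations and divide by their sum.

Fix $\Phi\in\CF$, with $\psi_j$, $\sigma_i$, and $j(i)$ as in~\eqref{E:reduce}, and let $E_j:=\bigcap_{j(i)=j}\sigma_i^{-1}A$. For $\tau\in D$, the set $\tau E_j$ is the union of those $A_T$ for which $T$ contains $\sigma_i\tau^{-1}$ for all $i$ with $j(i)=j$. Let $F_{j,\tau}$ be the sum of the corresponding $F_T$. Since $\tau$ preserves $\mu$ and $\CZ$, the bound~\eqref{E:FT} gives
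\[
\|\E(\one_{E_j}\mid\CZ)-F_{j,\tau}\circ\pi\circ\tau\|_{L^1}\leq\ve.
\]
We average this over $\tau$, and use~\eqref{E:Ej} and Proposition~\ref{P:char}. This gives
\begin{equation}\label{E:I}
\big|\lim_\nu t_\Phi(A_\nu)-I_\Phi\big|\leq k\ve,\qquad I_\Phi:=\int\prod_{j=1}^\ell\E_{\tau\in D}\,F_{j,\tau}\circ\pi\circ\tau\circ\psi_j\,d\mu.
\end{equation}

\smallskip
\textit{2. Changing the prime.} Add dummy variables so that all patterns in $\CF$ have the same parameters. Apply Theorem~\ref{T:change} to $\pi$ and the list of all the polynomials $\tau\circ\psi_j$, for $\tau\in D$ and $\Phi\in\CF$. We obtain maps $\tilde\pi_\nu\colon\F_{q_\nu}\to G/\Gamma$ such that, for every $\Phi\in\CF$,
\begin{equation}\label{E:Iq}
\lim_\nu\E_{(x,y)\in\F_{q_\nu}^{m+1}}\prod_{j=1}^\ell\E_{\tau\in D}\,F_{j,\tau}\big(\tilde\pi_\nu(\tau\psi_j(x,y))\big)=I_\Phi.
\end{equation}

\smallskip
\textit{3. A random set.} Write $q=q_\nu$. We glue local views together by the min-hash rule of Broder~\cite{Broder}, which here plays the role of a Rokhlin tower. Each $w\in\F_q$ receives a label that is uniform in $[0,1]$, and a random set $T_w\subseteq\Omega$ that equals $T$ with probability $F_T(\tilde\pi_\nu(w))$. All these choices are independent.

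For $z\in\F_q$, let $\tau_z\in D$ be the element for which the point $w_z:=\tau_zz$ has the least label. Ties are broken by a fixed ordering of $D$. Define
\[
B:=\{z\in\F_q\colon\tau_z^{-1}\in T_{w_z}\}.
\]

\smallskip
\textit{4. The expected count.} Fix $\Phi\in\CF$. Call $(x,y)$ \emph{generic} if the points $\rho\psi_j(x,y)$, with $\rho\in D\Sigma$ and $j\in[\ell]$, are distinct. The polynomials $\rho\circ\psi_j$ are distinct: the coefficient of $x$ and the constant term determine $\rho$, and then $Q_j$ is determined as well. Hence all but a proportion $O(1/q)$ of the pairs are generic.

Fix a generic pair, and put $z_j:=\psi_j(x,y)$. Let $\mathcal E$ be the event that
\[
\sigma_i\tau_{z_j}^{-1}\in T_{w_{z_j}}\quad\text{for all $i$, where $j=j(i)$}.
\]
The elements $\tau_{z_1},\ldots,\tau_{z_\ell}$ are independent and uniform in $D$, and they are independent of the sets $T_w$. The points $w_{z_j}$ are distinct. So the probability of $\mathcal E$ is
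\[
\prod_{j=1}^\ell\E_{\tau\in D}\,F_{j,\tau}(\tilde\pi_\nu(\tau z_j)).
\]

We compare $\mathcal E$ with the event that $\sigma_iz_{j(i)}\in B$ for all $i$. Let $\sigma=\sigma_i$ and $z=z_{j(i)}$. The points $w_{\sigma z}$ and $w_z$ differ only if the least label in $D\sigma z\cup Dz$ belongs to $D\sigma z\,\triangle\,Dz$. This has probability at most $\ve$. If they agree, then $\tau_{\sigma z}\sigma=\tau_z$ by genericity. In that case $\sigma z\in B$ exactly when $\sigma\tau_z^{-1}\in T_{w_z}$. Thus the two events coincide outside an event of probability at most $k\ve$.

Averaging over $(x,y)$ and using~\eqref{E:reduce} and~\eqref{E:Iq}, we find that the limit in $\nu$ of the expectation of $t_\Phi(B)$ is within $k\ve$ of $I_\Phi$.

\smallskip
\textit{5. Conclusion.} The event that $\sigma_i\psi_{j(i)}(x,y)\in B$ for all $i$ depends only on the choices made at the points $\rho\psi_j(x,y)$, with $\rho\in D\Sigma$ and $j\in[\ell]$. There are $O(1)$ such points, and each of them is uniformly distributed in $\F_q$ as $(x,y)$ varies. The events for two pairs $(x,y)$ and $(x',y')$ are therefore independent, except for a proportion $O(1/q)$ of the choices of the two pairs. So the variance of $t_\Phi(B)$ is $O(1/q)$.

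By Chebyshev's inequality, for large $\nu$ there is an outcome $B_\nu$ for which every $t_\Phi(B_\nu)$, $\Phi\in\CF$, is within $q_\nu^{-1/4}$ of its expectation. Together with~\eqref{E:I}, this proves~\eqref{E:goal}. The proof of Theorem~\ref{T:B}, and with it that of Theorem~\ref{T:A}, is complete. \qed

\end{document}
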